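\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\KS}{K_0\mathrm{Stck}}
\newcommand{\KV}{K_0\mathrm{Var}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\nufl}{\nu_{\mathrm{fl}}}
\newcommand{\ov}{\overline}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
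\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sha}{Sha}

\begin{document}

\title[The flasque motivic measure]{The flasque motivic measure and Noether's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to the Grothendieck ring of stacks an additive invariant, the {\em flasque motivic measure}, and use it to relate classes of classifying stacks to Noether's problem over a field $k$ of characteristic zero. For a finite abelian group $A$, we prove that $\{BA\}=1$ if and only if Noether's problem for $A$ has a positive answer over $k$. This settles a question of Ekedahl for abelian groups. For a split semisimple group $G$, we prove that the formula $\{BG\}=\{G\}^{-1}$ forces a positive answer to Noether's problem for the fundamental group of $G$. Consequently, over $\bbQ$ the formula fails for $PGL_{47}$ and for $PGL_p$ with $p$ any prime greater than $71$. We also confirm Bergh's suspicion that the corresponding formula for the group of projective monomial matrices is false in general.
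\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $k$ be a field. The {\em Grothendieck ring of stacks} $\KS(k)$ is generated by the classes $\{\mathcal X\}$ of algebraic $k$-stacks of finite type with affine stabilizers. These are subject to the scissor relations and to the relations $\{\mathcal E\}=\bbL^r\{\mathcal X\}$, where $\mathcal E\to \mathcal X$ is a vector bundle of rank $r$ and $\bbL:=\{\bbA^1\}$; see \cite{Ek1}. Point counting suggests the following {\em expected class formulas}:
\begin{equation}\label{eq:expected}
\{BG\}=1 \quad (G\text{ finite}), \qquad\qquad \{BG\}=\{G\}^{-1} \quad (G\text{ connected}).
\end{equation}
The second formula holds for special groups. It was proved, under mild hypotheses on $k$, for $PGL_2$ and $PGL_3$ by Bergh \cite{Bergh}, for $SO_n$ by Dhillon--Young and Talpo--Vistoli \cite{DY,TV}, and for $G_2$, $\mathrm{Spin}_7$ and $\mathrm{Spin}_8$ by Pirisi--Talpo \cite{PT}. Scavia \cite{Scavia} disproved it for a non-split torus.

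For a finite group $G$, {\em Noether's problem} asks whether the field $k(G):=k(x_g\,|\,g\in G)^G$ is rational over $k$. Ekedahl \cite{Ek2} showed that several counterexamples to Noether's problem, among them Swan's group $\bbZ/47$ over $\bbQ$ \cite{Swan}, also violate \eqref{eq:expected}. He asked whether there is an actual connection between the two problems; see \cite[\S6]{Ek2} and \cite[Question~1.1]{Scavia}. As noted in \cite[\S1]{Scavia}, no direct implication was known. In this article we prove that the two problems are equivalent for finite abelian groups. We also show that Noether's problem for abelian groups obstructs the expected class formula for {\em split connected} groups, notably for $PGL_p$ with $p$ prime.

\subsection*{Statement of results}
Let $k$ be a subfield of $\bbC$, $\ov k$ its algebraic closure in $\bbC$, and $\Gamma:=\Gal(\ov k/k)$. By a {\em $\Gamma$-module} we mean a finitely generated abelian group with a continuous $\Gamma$-action. It is a {\em permutation lattice} if it has a $\bbZ$-basis permuted by $\Gamma$. Let $\Fl(k)$ be the abelian group generated by the isomorphism classes $[M]$ of $\Gamma$-modules, subject to the relations
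$$ [M\oplus M']=[M]+[M'], \qquad\qquad [M]=[M/P]\quad \text{for every permutation lattice }P\subseteq M.$$
In particular, permutation lattices have class zero.

\begin{notation}
For a $k$-variety $X$, put $\ov X:=X_{\ov k}$. When $X$ is smooth and projective, $A_j(X)$ denotes the image of the cycle class map $\CH_j(\ov X)\to H_{2j}(X(\bbC),\bbZ)$. It is a $\Gamma$-module, by comparison with \'etale cohomology. For a finite group $A$, we write $\widehat A$ for the $\Gamma$-module $\Hom(A,\ov k^\times)$. Finally, $\Lambda$ denotes the subring $\bbZ[\bbL^{\pm1},(\bbL^j-1)^{-1}\,|\,j\geq 1]$ of $\KS(k)$.
\end{notation}

Our main tool is the following result.

\begin{theorem}\label{thm:main}
Let $k$ be a subfield of $\bbC$.
\begin{itemize}
\item[(i)] There is a unique additive map $\nufl\colon \KS(k)\to \Fl(k)((t^{-1}))$ such that $\nufl(\bbL x)=t\,\nufl(x)$ for all $x$ and $\nufl(\{X\})=\sum_j[A_j(X)]t^j$ for all smooth projective $X$. It vanishes on $\Lambda$, and $\nufl(\{\mathcal X\})$ has degree at most $\dim\mathcal X$.
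\item[(ii)] Let $A$ be a finite abelian group. If $[\widehat A]=0$ in $\Fl(k)$, then $k(A)$ is rational over $k$.
\end{itemize}
\end{theorem}

We call $\nufl$ the {\em flasque motivic measure}, since the relations defining $\Fl(k)$ are those of the theory of flasque resolutions \cite{CTS,Vos}. No multiplicativity is claimed. The construction is a variant of Ekedahl's N\'eron--Severi invariants \cite{Ek1,Ek2}, which he applied to $\bbZ/47$ through divisors. For split connected groups divisors give nothing. The main new step is an exact computation in codimension two (Proposition \ref{prop:codim2}), which requires no explicit compactification.

\section{Applications}
In this section $k$ is an arbitrary field of characteristic zero.

\subsection{Finite abelian groups}
\begin{theorem}\label{thm:abelian}
Let $G$ be a finite group and $A$ a finite abelian group, both regarded as constant group schemes.
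\begin{itemize}
\item[(i)] If $\{BG\}=1$ in $\KS(k)$, then $k(G^{\mathrm{ab}})$ is rational over $k$.
\item[(ii)] We have $\{BA\}=1$ in $\KS(k)$ if and only if $k(A)$ is rational over $k$.
\end{itemize}
\end{theorem}
Lenstra \cite{Lenstra} solved Noether's problem for abelian groups. Hence item (ii) determines all the pairs $(A,k)$ for which $\{BA\}=1$.

\begin{example}[Cyclic groups over $\bbQ$]\label{ex:cyclic}
Plans \cite[Cor.~1.2]{Plans} proved that $\bbQ(\bbZ/n)$ is rational if and only if
\begin{equation}\label{eq:list}
n \ \text{ divides }\ 2^2\cdot 3^m\cdot 5^2\cdot 7^2\cdot 11\cdot 13\cdot 17\cdot 19\cdot 23\cdot 29\cdot 31\cdot 37\cdot 41\cdot 43\cdot 61\cdot 67\cdot 71\ \text{ for some } m\geq 0.
\end{equation}
Therefore $\{B(\bbZ/n)\}=1$ in $\KS(\bbQ)$ exactly for these $n$. Ekedahl \cite{Ek2} had proved the equality for $n=2,3,4,5,7,11$ and disproved it for $n=47$.
\end{example}

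\begin{remark}[Non-constant groups]
Item (ii) does not extend to all commutative finite \'etale group schemes. Scavia \cite[Thm.~1.6]{Scavia} found one whose classifying stack is stably rational and has class different from $1$.
\end{remark}

\subsection{Split semisimple groups}
Let $G$ be a split semisimple $k$-group. Its fundamental group $\pi_1(G)$, the quotient of the cocharacter lattice by the coroot lattice, is regarded here as an abstract finite abelian group. By the Bruhat decomposition, $\{G\}$ is a unit of $\Lambda$.

\begin{theorem}\label{thm:semisimple}
Suppose that $\{BG\}=\{G\}^{-1}$ in $\KS(k)$ or, more generally, that $\{BG\}\in\Lambda$. Then $k(\pi_1(G))$ is rational over $k$. Equivalently, we have $\{B\pi_1(G)\}=1$.
\end{theorem}
Thus the second formula in \eqref{eq:expected} for $G$ implies the first one for $\pi_1(G)$. The constant group matters here: the kernel of the universal cover of $G$ is a product of groups $\mu_q$, and its classifying stack always has class $1$.

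\subsection{Projective linear groups}
Since $\pi_1(PGL_n)=\bbZ/n$, Theorem \ref{thm:semisimple} combines with the theorem of Plans, and with its extension to number fields by Kang \cite{Kang}, to give the following.

\begin{corollary}\label{cor:PGL}
\leavevmode
\begin{itemize}
\item[(i)] We have $\{BPGL_n\}\neq\{PGL_n\}^{-1}$ in $\KS(\bbQ)$ for every $n$ not satisfying \eqref{eq:list}. This includes the primes $47$, $53$, $59$ and all the primes greater than $71$.
\item[(ii)] If $k$ is a number field, then $\{BPGL_p\}\neq\{PGL_p\}^{-1}$ in $\KS(k)$ for every prime $p>71$ unramified in $k$.
\end{itemize}
\end{corollary}

\begin{remark}[Retract rationality]
For $p$ prime, $BPGL_p$ is retract rational by a theorem of Saltman \cite{Saltman}. So the failure in prime degree cannot be detected by the unramified cohomology of $BPGL_p$.
\end{remark}

\begin{remark}[Scope]
Our obstruction is arithmetic, and it vanishes when $k$ contains all roots of unity. We do not claim a converse to Theorem \ref{thm:semisimple}, and we do not decide whether $BPGL_n$ is stably rational.
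\end{remark}

\subsection{Monomial groups}
Let $PN_n=(\bbG_m^n/\bbG_m)\rtimes S_n$ be the group of monomial matrices in $PGL_n$. The expected class of $BPN_n$ is $\bbL^{n(n-1)}/\{PGL_n\}$. Bergh \cite[Thm.~2]{Bergh} proved that this is the actual class for $n=2,3$ over every field, and suggested that it might not be so for large $n$.

\begin{theorem}\label{thm:monomial}
If $\{BPN_n\}\in\Lambda$, then $k(\bbZ/n)$ is rational over $k$. In particular, $\{BPN_n\}\neq \bbL^{n(n-1)}/\{PGL_n\}$ in $\KS(\bbQ)$ for every $n$ not satisfying \eqref{eq:list}.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}
All fields have characteristic zero. For a variety over a subfield of $\bbC$, (co)homology means singular (co)homology of the complex points, with integer coefficients unless others are indicated.

\subsection*{Grothendieck ring of stacks}
By \cite[Thm.~1.2]{Ek1}, $\KS(k)$ is obtained from the Grothendieck ring of varieties $\KV(k)$ by inverting $\bbL$ and the elements $\bbL^j-1$. If $R$ is a special group, such as a quasi-split torus, then $\{R\}$ is invertible and
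\begin{equation}\label{eq:subgroup}
\{BH\}=\{R/H\}/\{R\}\qquad\text{for every closed subgroup } H\subseteq R;
\end{equation}
see \cite[\S1]{Ek1}.

\begin{remark}[Reduction to subfields of $\bbC$]\label{rk:reduction}
The groups in Theorems \ref{thm:abelian}, \ref{thm:semisimple} and \ref{thm:monomial} are defined over $\bbQ$. An identity $\{BG\}=x$ with $x\in\Lambda$ follows from finitely many relations, so it already holds over a finitely generated subfield $k_0\subseteq k$. Moreover, if $k_0(A)$ is rational over $k_0$, then $k(A)$ is rational over $k$. When deducing rationality from such an identity, we may therefore assume that $k\subseteq\bbC$.
\end{remark}

\subsection*{Lattices and tori}
Let $\Delta$ be a finite group. A $\Delta$-lattice is {\em invertible} if it is a direct summand of a permutation lattice. It is {\em coflasque} if its first cohomology vanishes on every subgroup of $\Delta$. Invertible lattices are coflasque. By Shapiro's lemma,
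\begin{equation}\label{eq:ext}
\Ext^1_\Delta(P,Q)=0\qquad\text{for $P$ a permutation lattice and $Q$ coflasque.}
\end{equation}
Two lattices $Q,Q'$ are {\em similar} if $Q\oplus P\simeq Q'\oplus P'$ for some permutation lattices $P,P'$. The similarity classes of invertible lattices form a group $\mathrm{Inv}(\Delta)$. We use two classical facts:
\begin{itemize}
\item If $\Delta$ is cyclic, every coflasque $\Delta$-lattice is invertible (Endo--Miyata \cite{EM}; see also \cite{CTS}).
\item A torus split by a Galois extension with group $\Delta$, with character lattice $I$, is stably rational if and only if there is an exact sequence $0\to I\to P_1\to P_2\to 0$ with $P_1,P_2$ permutation $\Delta$-lattices \cite[\S4.7]{Vos}.
\end{itemize}

\subsection*{Lenstra's theorem}
Let $A$ be a finite abelian group and put $m(A,p,s):=\dim_{\mathbb F_p}(p^{s-1}A/p^sA)$. Let $K/k$ be a finite cyclic extension, $\tau$ a generator of its Galois group, and $\zeta$ a root of unity of order $[K:k]$. Consider the following ideal of $\bbZ[\zeta]$:
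$$\mathfrak a_K(A):=\prod (p,\zeta-t_p)^{m(A,p,s)}.$$
The product runs over the odd prime powers $p^s$ with $k(\mu_{p^s})=K$, and $t_p$ is an integer such that $\tau$ acts on $\mu_p$ as the $t_p$-th power.

\begin{theorem}[{\cite[Main Theorem and Rk.~5.7]{Lenstra}}]\label{thm:Lenstra}
Let $2^a$ be the largest power of $2$ dividing the exponent of $A$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] The field $k(A)$ is rational over $k$.
\item[(ii)] The field $k(A)$ is stably rational over $k$.
\item[(iii)] The extension $k(\mu_{2^a})/k$ is cyclic, and $\mathfrak a_K(A)$ is principal for every finite cyclic extension $K/k$.
\end{itemize}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}
{\bf Item (i).} Let $X$ be smooth and projective, $Z\subset X$ a smooth closed subvariety of codimension $c$, and $E\subset \mathrm{Bl}_ZX$ the exceptional divisor. The blow-up and projective bundle decompositions of Chow groups and of homology are induced by the same correspondences, which are defined over $k$. Hence they give isomorphisms of $\Gamma$-modules
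$$A_j(\mathrm{Bl}_ZX)\simeq A_j(X)\oplus\bigoplus_{i=1}^{c-1}A_{j-i}(Z),\qquad\qquad A_j(E)\simeq\bigoplus_{i=0}^{c-1}A_{j-i}(Z).$$
By Bittner's presentation \cite[Thm.~3.1]{Bittner}, the formula of the statement defines an additive map $\KV(k)\to\Fl(k)[t]$. Since $A_j(X\times\bbP^1)\simeq A_j(X)\oplus A_{j-1}(X)$, it turns multiplication by $\bbL$ into multiplication by $t$. The elements $t$ and $t^j-1$ are units of $\bbZ((t^{-1}))$, so the map extends uniquely to $\KS(k)$. The extension vanishes on $\Lambda$ because $\nufl(1)=[\bbZ]=0$.

By resolution of singularities, the class of a variety of dimension $d$ is an integer combination of classes of smooth projective varieties of dimension at most $d$. This gives the degree bound for varieties. A stack is stratified by quotients of varieties $Z$ by groups $GL_r$. Such a quotient has class $\{Z\}/\{GL_r\}$, and $\{GL_r\}$ is monic of degree $r^2$ in $\bbL$. The bound follows in general.

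\smallskip

For item (ii), we construct two families of homomorphisms on $\Fl(k)$, one for each half of Lenstra's criterion. The first comes from the Grunwald--Wang theorem. For an open subgroup $\Gamma'\subseteq\Gamma$ and a $\Gamma$-module $M$, put
$$\Sha^i(\Gamma',M):=\ker\Big(H^i(\Gamma',M)\too\prod_{g\in\Gamma'}H^i(\ov{\langle g\rangle},M)\Big).$$

\begin{lemma}\label{lem:sha}
The assignment $[M]\mapsto \#\Sha^1(\Gamma',M)$ defines a homomorphism $\Fl(k)\to\bbQ^\times$.
\end{lemma}
\begin{proof}
Let $\Gamma''\subseteq\Gamma'$ be an open normal subgroup acting trivially on $M$. A class in $\Sha^1(\Gamma',M)$ restricts to zero in $H^1(\Gamma'',M)=\Hom(\Gamma'',M)$. So $\Sha^1(\Gamma',M)$ lies in the finite group $H^1(\Gamma'/\Gamma'',M)$. Its formation commutes with direct sums.

Let $P\subseteq M$ be a permutation lattice. Its first cohomology vanishes on every closed subgroup of $\Gamma$. Hence $H^1(-,M)\to H^1(-,M/P)$ is injective on every closed subgroup. Moreover, $\Sha^2(\Gamma',P)=0$. Indeed, $H^2(\Gamma',\bbZ[\Gamma'/\Gamma_0])=\Hom(\Gamma_0,\bbQ/\bbZ)$, and the value of such a character at $g\in\Gamma_0$ is determined by the restriction of the class to $\ov{\langle g\rangle}$. Therefore every class in $\Sha^1(\Gamma',M/P)$ lifts uniquely to $H^1(\Gamma',M)$, and the lift lies in $\Sha^1(\Gamma',M)$. Thus $\Sha^1(\Gamma',M)\simeq\Sha^1(\Gamma',M/P)$.
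\end{proof}

Now let $K/k$ be a finite cyclic extension with group $\Delta$, and write $M^K:=M^{\Gal(\ov k/K)}$. Choose a permutation $\Delta$-lattice $P$ and a map $P\to M^K$ which is surjective on $H$-invariants for every subgroup $H\subseteq\Delta$. Its kernel $Q$ is coflasque, hence invertible. Let $c_K(M)$ be the class of $Q$ in $\mathrm{Inv}(\Delta)$.

\begin{lemma}\label{lem:cK}
The assignment $[M]\mapsto c_K(M)$ defines a homomorphism $\Fl(k)\to\mathrm{Inv}(\Delta)$.
\end{lemma}
\begin{proof}
Let $P'\to M^K$ be a second choice, with kernel $Q'$. The fiber product $P\times_{M^K}P'$ is an extension of $P'$ by $Q$ and also of $P$ by $Q'$. By \eqref{eq:ext}, we get $Q\oplus P'\simeq Q'\oplus P$. So $c_K(M)$ is well defined, and it is clearly additive on direct sums.

Let $P_0\subseteq M$ be a permutation lattice. Since $H^1(-,P_0)$ vanishes on open subgroups, the map $M^K\to(M/P_0)^K$ is surjective on $H$-invariants for every $H$. Its kernel $P_0^K$ is a permutation $\Delta$-lattice. We can therefore compute $c_K(M/P_0)$ with the composite $P\to M^K\to (M/P_0)^K$. The kernel of this composite is an extension of $P_0^K$ by $Q$, which splits by \eqref{eq:ext}. Hence $c_K(M/P_0)=c_K(M)$.
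\end{proof}

{\bf Item (ii).} Assume that $[\widehat A]=0$, and let $e$ be the exponent of $A$. We verify condition (iii) of Theorem \ref{thm:Lenstra}.

Suppose that $k(\mu_{2^a})/k$ is not cyclic. Then $a\geq3$, and its Galois group contains the subgroup $V\subseteq(\bbZ/2^a)^\times$ generated by $\sigma=-1$ and $\tau=1+2^{a-1}$. Define a cocycle $z\colon V\to\bbZ/2^a$ by $z_1=z_\sigma=0$ and $z_\tau=z_{\sigma\tau}=2^{a-1}$. It is a coboundary on each cyclic subgroup of $V$, because $\tau-1=2^{a-1}$ and $\sigma\tau-1$ is twice a unit. It is not a coboundary on $V$: the equation $(\sigma-1)x=0$ forces $x$ to be even, and then $(\tau-1)x=0$. Let $\Gamma'\subseteq\Gamma$ be the preimage of $V$. By inflation, $\Sha^1(\Gamma',\mu_{2^a})\neq0$. Since $\mu_{2^a}$ is a direct summand of $\widehat A$, this contradicts Lemma \ref{lem:sha}. Hence $k(\mu_{2^a})/k$ is cyclic.

Next, let $K/k$ be a finite cyclic extension. Put $w:=\#\mu_e(K)$ and $B:=A/wA$, so that $\widehat A^K=\widehat B$. Let $\bbZ[\widehat B]$ be the permutation lattice on the set $\widehat B$. The tautological map $\bbZ[\widehat B]\to\widehat B$ is surjective on all invariants, so its kernel $I$ represents $c_K(\widehat A)$. By Lemma \ref{lem:cK}, $I$ is similar to the zero lattice. Diagonalizing the regular representation of $B$ over $K$ shows that $k(B)$ is the function field of the torus with character lattice $I$. Therefore $k(B)$ is stably rational, and $\mathfrak a_K(B)$ is principal by Theorem \ref{thm:Lenstra}.

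Finally, suppose that $k(\mu_{p^s})=K$. If $p^s\mid e$, then $p^s\mid w$ and so $m(B,p,s)=m(A,p,s)$. Otherwise both numbers are zero. Thus $\mathfrak a_K(A)=\mathfrak a_K(B)$ is principal. \qed

\section{Properties of the flasque motivic measure}\label{sec:properties}
In this section $k\subseteq\bbC$ and $G$ is a linear algebraic $k$-group. An {\em approximation of $BG$} is a smooth quasi-projective variety $U=W^\circ/G$. Here $W^\circ$ is an invariant open subset of a representation $W$, its complement has codimension at least $3$, and $W^\circ\to U$ is a $G$-torsor. Approximations exist with this codimension arbitrarily large \cite[Rk.~1.4]{Totaro}. We have $H^i(U)=H^i(BG)$ for $i\leq3$. Put $d:=\dim U$.

\begin{lemma}\label{lem:approx}
If $\{BG\}\in\Lambda$, then the coefficients of $t^{d-1}$ and $t^{d-2}$ in $\nufl(\{U\})$ are zero.
\end{lemma}
\begin{proof}
The difference $\bbL^{\dim W}\{BG\}-\{U\}$ is the class of the stack quotient of $W\setminus W^\circ$ by $G$, which has dimension at most $d-3$. Apply Theorem \ref{thm:main}(i).
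\end{proof}

Choose a smooth projective compactification $X$ of $U$ such that $D:=X\setminus U$ is a strict normal crossings divisor over $k$, and order the $k$-irreducible components of $D$. Let $D^{(j)}$ be the disjoint union of the $j$-fold intersections of these components, with $D^{(0)}:=X$. Each $D^{(j)}$ is smooth and projective of dimension $d-j$, or empty, and
\begin{equation}\label{eq:strata}
\{U\}=\sum_{j\geq0}(-1)^j\{D^{(j)}\}.
\end{equation}
Note that $A_{d-j}(D^{(j)})$ is the permutation lattice on the geometric components of $D^{(j)}$.

\subsection*{Codimension one}
\begin{proposition}\label{prop:codim1}
If $G$ is a finite constant group, the coefficient of $t^{d-1}$ in $\nufl(\{U\})$ is $[\widehat G]$.
\end{proposition}
\begin{proof}
By \eqref{eq:strata}, the coefficient is $[A_{d-1}(X)]$. Since $X$ is unirational, $A_{d-1}(X)=\Pic(\ov X)$. The variety $\ov{W^\circ}$ has trivial Picard group and only constant units. Hence $\ov U$ has only constant units, and $\Pic(\ov U)=\widehat G$. This gives an exact sequence $0\to A_{d-1}(D^{(1)})\to\Pic(\ov X)\to\widehat G\to0$ whose first term is a permutation lattice.
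\end{proof}

\subsection*{Codimension two}
For $q\geq2$, fix an embedding of the constant group $\bbZ/q$ into some $SL_m$ over $k$. Put
$$U_q:=(\bbZ/q)\backslash SL_m,\qquad\qquad Y_q:=U_q\times\bbG_m.$$
These are smooth affine varieties. Since $SL_m$ has trivial Picard group and only constant units over $\ov k$, we have $\Pic(\ov U_q)=\mu_q$ as a $\Gamma$-module. Since $SL_m(\bbC)$ is $2$-connected, we have $\pi_1(U_q(\bbC))=\bbZ/q$, and the first Chern class is a bijection
$$\Pic(\ov U_q)\simeq H^2(U_q)=\Hom(\bbZ/q,\bbQ/\bbZ).$$
A $G$-torsor $E$ over $Y_q$ defines a {\em residue map}
$$\res_E\colon H^3(BG)\too H^3(Y_q)\too H^4_{U_q\times0}(U_q\times\bbA^1)\simeq H^2(U_q).$$

\begin{proposition}\label{prop:codim2}
Assume that the following conditions hold:
\begin{itemize}
\item[(a)] We have $H^2(BG,\bbQ)=0$.
\item[(b)] Every representation of $G_{\ov k}$ is defined over $k$.
\item[(c)] There are $G$-torsors $E_i$ over $Y_{q_i}$, for $1\leq i\leq s$, such that $(\res_{E_i})_i\colon H^3(BG)\to\bigoplus_iH^2(U_{q_i})$ is bijective.
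\end{itemize}
Let $U$ be an approximation of $BG$ such that the codimension of $W\setminus W^\circ$ exceeds every $\dim Y_{q_i}$. Then the coefficient of $t^{d-2}$ in $\nufl(\{U\})$ is $-\sum_i[\mu_{q_i}]$.
\end{proposition}
\begin{proof}
Using Poincar\'e duality, consider the $\Gamma$-modules
$$P:=A_{d-2}(D^{(2)})=H^0(D^{(2)}),\qquad N:=A_{d-2}(D^{(1)})\subseteq H^2(D^{(1)}),\qquad C:=A_{d-2}(X)\subseteq H^4(X).$$
By \eqref{eq:strata}, the coefficient in question is $[C]-[N]$. The module $N$ is the N\'eron--Severi group. It is saturated in $H^2(D^{(1)})$ by the Lefschetz $(1,1)$-theorem. The alternating Gysin maps are $\Gamma$-equivariant and form a complex $P\stackrel{\delta}{\to}N\to C$. Let $J\subseteq C$ be the image of $N$. We show that $[N]=[J]+\sum_i[\mu_{q_i}]$ and that $[C]=[J]$.

\smallskip

{\em Step 1: the homology of the complex.} Consider the Mayer--Vietoris spectral sequence
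$$E^1_{a,b}=H_b(D^{(a+1)})\Longrightarrow H_{a+b}(D).$$
In total degree $2d-4$, the only possibly non-zero terms are $H^2(D^{(1)})$, $H^1(D^{(2)})$ and $H^0(D^{(3)})$, for $a=0,1,2$. The last two are torsion-free. In total degree $2d-3$, the terms with $a\geq2$ vanish for dimension reasons. So the only differential arriving in total degree $2d-4$ is $\delta$. We obtain an exact sequence
$$P\stackrel{\delta}{\too}H^2(D^{(1)})\stackrel{\gamma}{\too}H_{2d-4}(D)=H^4_D(X)$$
in which $\gamma$ has torsion-free cokernel. By \cite[Cor.~3.2.13]{Deligne}, $\ker(\delta)\otimes\bbQ=\mathrm{gr}^W_4H^2(U,\bbQ)$, which is zero by (a). Hence $\delta$ is injective. Put $S:=N/\delta P$, and identify it with $\gamma(N)\subseteq H^4_D(X)$. Then $[N]=[S]$ in $\Fl(k)$.

Consider now the exact sequence
$$H^3(U)\stackrel{\partial}{\too}H^4_D(X)\too H^4(X).$$
By (c), the group $H^3(U)$ is finite. So for $h\in H^3(U)$, the class $\partial h$ is torsion, and therefore equals $\gamma(z)$ for some $z\in H^2(D^{(1)})$. A non-zero multiple of $z$ lies in $\delta P\subseteq N$, so $z\in N$ by saturation. This proves that $\partial H^3(U)\subseteq S$. Consequently,
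\begin{equation}\label{eq:kernel}
\ker(S\twoheadrightarrow J)=\partial H^3(U).
\end{equation}

\smallskip

{\em Step 2: an equivariant retraction.} Fix $i$ and write $q=q_i$, $E=E_i$. The vector bundle $E\times^GW$ over the affine variety $Y_q$ is globally generated. Its closed subset $E\times^G(W\setminus W^\circ)$ has codimension greater than $\dim Y_q$. Since $k$ is infinite, a general section defined over $k$ avoids this subset. Such a section gives a $k$-morphism $f\colon Y_q\to U$ under which $W^\circ\to U$ pulls back to $E$.

By resolving the closure of the graph of $f$, we obtain a smooth $k$-variety $\widetilde Y$, a proper morphism $\pi\colon\widetilde Y\to U_q\times\bbA^1$ which is an isomorphism over $Y_q$, and an extension $\widetilde f\colon\widetilde Y\to X$ of $f$. Put $\widetilde Y_0:=\pi^{-1}(U_q\times0)$, so that $\widetilde f^{-1}(D)\subseteq\widetilde Y_0$. Define
$$r_i\colon H^4_D(X)\stackrel{\widetilde f^*}{\too}H^4_{\widetilde Y_0}(\widetilde Y)\stackrel{\pi_*}{\too}H^4_{U_q\times0}(U_q\times\bbA^1)\simeq H^2(U_q)\simeq\mu_q.$$
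Boundary maps commute with pull-back and with proper push-forward. Therefore $r_i\circ\partial=\res_{E_i}$.

The restriction of $r_i$ to $S$ is $\Gamma$-equivariant. To see this, put $e:=\dim Y_q$. Refined pull-back and proper push-forward of cycles give an equivariant composite
$$\Pic(\ov{D^{(1)}})\too\CH_{d-2}(\ov D)\too\CH_{e-2}((\widetilde Y_0)_{\ov k})\too\CH_{e-2}(\ov U_q)=\Pic(\ov U_q)=\mu_q.$$
These operations are compatible with cycle classes \cite[\S8.1, \S19.1, \S19.2]{Fulton}. So this composite is the equivariant surjection $\Pic(\ov{D^{(1)}})\to S$ followed by $r_i$, which proves the equivariance.

By (c) and \eqref{eq:kernel}, the map $(r_i)_i\colon S\to\bigoplus_i\mu_{q_i}$ is bijective on the kernel of $S\to J$. Hence $S\simeq J\oplus\bigoplus_i\mu_{q_i}$ as $\Gamma$-modules, and $[N]=[J]+\sum_i[\mu_{q_i}]$.

\smallskip

{\em Step 3: the cokernel.} We use Totaro's observation \cite{Totaro} that codimension two cycles on $\ov U$ come from Chern classes of representations. The group $K_0(\ov U)$ is a quotient of the representation ring of $G_{\ov k}$, by localization and homotopy invariance in equivariant $K$-theory \cite{Thomason}. For a subvariety $Z\subset\ov U$ of codimension two, we have $c_2(\mathcal O_Z)=-[Z]$; see \cite[\S15.3]{Fulton}. By (b), it follows that every class in $\CH^2(\ov U)$ is represented by a cycle defined over $k$.

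The localization sequence for Chow groups now shows that $C$ is generated by $J$ and finitely many $\Gamma$-invariant classes. This gives an equivariant surjection $J\oplus\bbZ^r\to C$, where $\Gamma$ acts trivially on $\bbZ^r$. Its kernel embeds in $\bbZ^r$, so it is a permutation lattice. Hence $[C]=[J]$, and the proof is complete.
\end{proof}

\begin{corollary}\label{cor:codim2}
If $G$ satisfies conditions (a), (b), (c) and $\{BG\}\in\Lambda$, then $k(\bigoplus_i\bbZ/q_i)$ is rational over $k$.
\end{corollary}
\begin{proof}
Combine Lemma \ref{lem:approx}, Proposition \ref{prop:codim2} and Theorem \ref{thm:main}(ii).
\end{proof}

\begin{remark}[Computing residues]\label{rk:residue}
Let $\theta\colon S^1\times S^1\to Y_q(\bbC)$ be the product of a loop generating $\pi_1(U_q(\bbC))$ with the unit circle of $\bbC^\times$. Let $\theta_E\in H_2(BG)$ be the image of the fundamental class under $\theta$ and the classifying map of $E$. Up to sign, the map $H^3(Y_q)\to H^2(U_q)$ is the slant product with the unit circle, and it commutes with the Bockstein $\beta$. Therefore, for $u\in H^2(BG,\bbQ/\bbZ)$, the character $\res_E(\beta u)\in\Hom(\bbZ/q,\bbQ/\bbZ)$ sends the generator to $\pm\langle u,\theta_E\rangle$.
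\end{remark}

\section{Proof of Theorem \ref{thm:abelian}}
{\bf Item (i).} By Remark \ref{rk:reduction}, we may assume that $k\subseteq\bbC$. Lemma \ref{lem:approx} and Proposition \ref{prop:codim1} give $[\widehat G]=0$. Since $G$ and $G^{\mathrm{ab}}$ have the same characters, Theorem \ref{thm:main}(ii) applies.

\smallskip

For item (ii) we need a cancellation lemma. Its proof is the standard id\`ele argument of integral representation theory.

\begin{lemma}[Cancellation]\label{lem:cancellation}
Let $\Delta$ be a finite abelian group, $P$ a permutation $\Delta$-lattice, and $I$ a $\Delta$-lattice similar to $P$. Assume that $I\otimes\bbZ_p\simeq P\otimes\bbZ_p$ for every prime $p$. Then $I\oplus S\simeq P\oplus S$, where $S:=\bigoplus_{H\subseteq\Delta}\bbZ[\Delta/H]$.
\end{lemma}
\begin{proof}
Write $\bbQ[\Delta]=\prod_\rho F_\rho$, where $\rho$ runs over the cyclic quotients of $\Delta$. Here $F_\rho$ is the cyclotomic field of the faithful characters of $\rho$; let $O_\rho$ be its ring of integers. Put $L:=P\oplus S$ and $L':=I\oplus S$, and regard both as lattices in $L\otimes\bbQ$. The algebra $\mathcal E:=\mathrm{End}_\Delta(L\otimes\bbQ)$ is a product of matrix algebras, one over each $F_\rho$. By hypothesis, $L'_p=g_pL_p$ for some $g_p\in(\mathcal E\otimes\bbQ_p)^\times$. We take $g_p=1$ whenever $L'_p=L_p$, which holds for almost all $p$.

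The projection of $\bbZ[\Delta/H]$ to the $F_\rho$-component is $O_\rho$ or $0$. Since $L$ and $L'$ are similar to permutation lattices, their projections to this component have trivial Steinitz class. So the fractional ideal of $O_\rho$ with local generators $\det_\rho(g_p)$ is principal. After moving $L'$ by an element of $\mathcal E^\times$, we may assume that $\det_\rho(g_p)\in(O_\rho\otimes\bbZ_p)^\times$ for all $\rho$ and $p$.

Every element of $\prod_\rho(O_\rho\otimes\bbZ_p)^\times$ is the determinant of an automorphism of $S_p$. Indeed, the surjection of semilocal rings $\bbZ_p[\rho]\to O_\rho\otimes\bbZ_p$ is surjective on units. Multiplication by a unit on the summand $\bbZ_p[\rho]$ of $S_p$ affects only the determinants indexed by quotients of $\rho$. We can therefore prescribe the determinants one at a time, in decreasing order of $\#\rho$.

Hence we may assume that every $g_p$ has determinant $1$. By strong approximation for special linear groups, there is $h\in\mathcal E^\times$ such that $hL_p=g_pL_p$ for all $p$. Then $hL=L'$.
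\end{proof}

{\bf Item (ii).} One implication is item (i). Conversely, assume that $k(A)$ is rational. Write $A$ as a direct sum of cyclic groups $\bbZ/q$ with $q=p^a$ a prime power; below, $q$ runs over these summands, with repetitions. By Theorem \ref{thm:Lenstra}, each group $\Delta_q:=\Gal(k(\mu_q)/k)\subseteq(\bbZ/q)^\times$ is cyclic. A primitive $q$-th root of unity embeds $\bbZ/q$ in the quasi-split torus $R_q:=R_{k(\mu_q)/k}\bbG_m$. The quotient torus $T_q$ has character lattice $I_q:=\ker(\bbZ[\Delta_q]\to\mu_q)$. By \eqref{eq:subgroup},
\begin{equation}\label{eq:BA}
\{BA\}=\prod_q\{T_q\}/\{R_q\}.
\end{equation}
The torus $\prod_qR_q$ is open in a faithful linear representation of $A$. By the no-name lemma, $\prod_qT_q$ is therefore stably rational.

Call $q$ {\em exceptional} if $q=2^a\geq4$ and $\Delta_q=\{\pm1\}$. In that case
$$I_q=\{(x,y)\in\bbZ^2\,|\,x\equiv y \bmod q\}=\bbZ(1,1)\oplus\bbZ(q/2,-q/2).$$
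So $T_q\simeq\bbG_m\times(R_q/\bbG_m)$ is rational and has the same class as $R_q$. We may thus discard the exceptional factors.

Let $q$ be non-exceptional, $m:=\#\Delta_q$, and $\sigma$ a generator of $\Delta_q$. We claim that $\sigma$ is represented by an integer $b$ with $v_p(b^m-1)=a$. If $p\nmid m$, this holds for one of $b$ and $b+q$, for any representative $b$. If $p\mid m$, then $b^{m/p}$ has order $p$ modulo $q$. For $p$ odd, this means that $b^{m/p}=1+up^{a-1}$ with $p\nmid u$ and $a\geq2$. For $p=2$, the congruence $b^{m/2}\equiv-1 \pmod q$ would force $m=2$, since $-1$ is not a square modulo $4$; this is the exceptional case. So $a\geq3$ and $b^{m/2}=\pm1+u2^{a-1}$ with $u$ odd. In both cases the claim follows by taking the $p$-th power.

The lattice $I_q$ is the ideal $(\sigma-b,q)$ of $\bbZ[\Delta_q]$. At primes other than $p$ it is the unit ideal. At $p$ it is generated by the non-zero-divisor $\sigma-b$, because $\bbZ_p[\Delta_q]/(\sigma-b)=\bbZ_p/(b^m-1)=\bbZ/q$. Hence $I_q$ is a locally free $\bbZ[\Delta_q]$-module of rank one.

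Let $\Delta$ be the abelian Galois group of the compositum of the fields $k(\mu_q)$. Put $I:=\bigoplus_qI_q$ and $P:=\bigoplus_q\bbZ[\Delta_q]$. We have shown that $I$ is an invertible $\Delta$-lattice, isomorphic to $P$ at every prime. Stable rationality gives an exact sequence $0\to I\to P_1\to P_2\to0$ with $P_1,P_2$ permutation lattices. It splits by \eqref{eq:ext}, so $I$ is similar to $P$. By Lemma \ref{lem:cancellation}, there is a quasi-split torus $R$ with $R\times\prod_qT_q\simeq R\times\prod_qR_q$. Since $\{R\}$ is invertible, \eqref{eq:BA} gives $\{BA\}=1$. \qed

\section{Proof of Theorem \ref{thm:semisimple}}\label{sec:semisimple}
By Remark \ref{rk:reduction}, we may assume that $k\subseteq\bbC$. We identify $\pi_1(G)$ with $\pi_1(G(\bbC))$. The torsors required by Proposition \ref{prop:codim2} will be built from algebraic loops of finite order.

\begin{notation}
Let $C_m(y)\in GL_m(k[y^{\pm1}])$ be the companion matrix of $x^m+(-1)^my$. It is a monomial matrix with $\det C_m(y)=y$ and $C_m(y)^m=(-1)^{m-1}y$.
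\end{notation}

\begin{lemma}\label{lem:loops}
Every element of $\pi_1(G)$ of order $q\geq 2$ is the class of a loop $g\in G(k[y^{\pm1}])$ with $g^q=1$.
\end{lemma}
\begin{proof}
The reduction to type $A$ follows Borel--Friedman--Morgan \cite{BFM}. Let $\widetilde G$ be the universal cover of $G$. Represent the given element by a cocharacter $\lambda=\sum_\alpha r_\alpha\alpha^\vee$, where $\alpha$ runs over the simple roots and $r_\alpha\in\frac1q\bbZ$. The cocharacter $q\lambda$ of $\widetilde G$ restricts to a homomorphism
$$c\colon\mu_q\too\ker(\widetilde G\to G),\qquad c(\zeta)=\prod_\alpha\alpha^\vee(\zeta^{qr_\alpha}).$$
Consider the Levi subgroup of $\widetilde G$ whose simple roots are the $\alpha$ with $r_\alpha\notin\bbZ$. Its derived group is a product $\prod_jH_j$ of split, simply connected, almost simple groups. The map $c$ lands in the center of this product; let $c_j$ be its components.

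The fundamental weight of $H_j$ attached to $\alpha$ pulls back along $c_j$ to the non-trivial character $\zeta\mapsto\zeta^{qr_\alpha}$. So no fundamental weight of $H_j$ lies in its root lattice. Outside type $A$, the highest short root is a fundamental weight. Therefore $H_j\simeq SL_{q_j}$ for some $q_j$, and the scalar character $c_j$ has order exactly $q_j$. Thus $q_j\mid q$ and $c_j(\zeta)=\zeta^{u_jq/q_j}$ for some integer $u_j$. Put
$$h_j(z):=z^{q/q_j}C_{q_j}(z^q)^{-1}\in SL_{q_j}(k[z^{\pm1}]),\qquad\qquad h:=\prod_jh_j^{u_j}\in\widetilde G(k[z^{\pm1}]).$$
Then $h(\zeta z)=c(\zeta)h(z)$ for $\zeta\in\mu_q$. So the image of $h$ in $G$ has the form $g(z^q)$ with $g\in G(k[y^{\pm1}])$. The path $h(e^{2\pi is/q})$, $0\leq s\leq1$, lifts the loop $g(e^{2\pi is})$, and its endpoints differ by $c(e^{2\pi i/q})$. The endpoints of a lift of $\lambda$ differ by the same element. Hence $g$ and $\lambda$ have the same class in $\pi_1(G)$.

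Finally, $h_j^{q_j}=(-1)^{q_j-1}$, so the $j$-th component of $h^q$ is $(-1)^{(q_j-1)u_jq/q_j}$. The integer $(q-q_j)q/q_j$ is even, so this component equals $(-1)^{(q-1)u_jq/q_j}=c_j((-1)^{q-1})$. Therefore $h^q=c((-1)^{q-1})$, and $g^q=1$.
\end{proof}

Given $g\in G(k[y^{\pm1}])$ with $g^q=1$, let a generator $\sigma$ of $\bbZ/q$ act on $SL_m\times\bbG_m\times G$ by $(x,y,a)\mapsto(\sigma x,y,g(y)a)$. The quotient is a $G$-torsor $E(g)$ over $Y_q$. Its pull-back to the torus $S^1\times S^1$ of Remark \ref{rk:residue} is obtained from the trivial bundle on a cylinder by gluing the two ends with $g$. Hence, under the identifications $H_2(BG)=\pi_2(BG)=\pi_1(G)$,
\begin{equation}\label{eq:clutching}
\theta_{E(g)}\ \text{ is, up to sign, the class of the loop } g.
\end{equation}

We now check the hypotheses of Proposition \ref{prop:codim2}. Since $G$ is semisimple, $H^2(BG,\bbQ)=H^3(BG,\bbQ)=0$. This gives (a), and shows that the Bockstein identifies $H^3(BG)$ with $H^2(BG,\bbQ/\bbZ)=\Hom(\pi_1(G),\bbQ/\bbZ)$. Condition (b) holds because $G$ is split.

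For (c), write $\pi_1(G)=\bigoplus_i\langle\lambda_i\rangle$ with $\lambda_i$ of order $q_i$. Choose loops $g_i$ as in Lemma \ref{lem:loops}, and put $E_i:=E(g_i)$. By \eqref{eq:clutching} and Remark \ref{rk:residue}, $\res_{E_i}$ is, up to sign, the restriction of characters from $\pi_1(G)$ to $\langle\lambda_i\rangle$. This proves (c).

By Corollary \ref{cor:codim2}, $k(\pi_1(G))$ is rational over $k$. The last assertion of the theorem is Theorem \ref{thm:abelian}(ii). \qed

\section{Proof of Theorem \ref{thm:monomial}}
The field $k(\bbZ/n)$ is rational for $n\leq3$, so we assume that $n\geq4$. We may again assume that $k\subseteq\bbC$. Write $G:=PN_n=T\rtimes S_n$. The character lattice of $T$ is $L:=\ker(\bbZ^n\stackrel{\Sigma}{\to}\bbZ)$. We check the hypotheses of Proposition \ref{prop:codim2}.

\smallskip

{\bf Condition (a).} We have $H^2(BG,\bbQ)=(L\otimes\bbQ)^{S_n}=0$.

\smallskip

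{\bf Condition (b).} Representations of $G_{\ov k}$ are semisimple. By Clifford theory, each irreducible one is induced from a representation $\chi\otimes V$ of $T\rtimes S_\chi$. Here $\chi\in L$, the group $S_\chi$ is its stabilizer, and $V$ is an irreducible representation of $S_\chi$. Since $S_\chi$ is a product of symmetric groups, $V$ is defined over $\bbQ$, and so is the induced representation.

\smallskip

{\bf Condition (c).} By Schur \cite{Schur}, $H^3(S_n,\bbZ)=H^2(S_n,\bbQ/\bbZ)=\bbZ/2$, and lifts of $(12)$ and $(34)$ to the non-trivial central extension anticommute. The sequence defining $L$ gives $H^1(S_n,L)=\bbZ/n$. In total degree $3$, the only terms of the spectral sequence of $BT\to BG\to BS_n$ are $H^3(S_n,\bbZ)$ and $H^1(S_n,L)$. So $\#H^3(BG)\leq2n$.

The image $g$ of $C_n(y)$ in $G(k[y^{\pm1}])$ satisfies $g^n=1$. Let $E_1:=E(g)$ be the associated $G$-torsor over $Y_n$, constructed as in \S\ref{sec:semisimple}. Let $E_2$ be the $G$-torsor over $Y_2$ induced from the $(\bbZ/2)^2$-torsor $SL_m\times\bbG_m\to U_2\times\bbG_m$, $(x,z)\mapsto(x,z^2)$, by sending the two generators to $(12)$ and $(34)$. Consider
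$$(\res_{E_1},\res_{E_2})\colon H^3(BG)\too\bbZ/n\oplus\bbZ/2.$$

Since $\det C_n(y)=y$, the loop $g$ generates $\pi_1(PGL_n)$. By \eqref{eq:clutching}, $\res_{E_1}$ is therefore surjective on the classes pulled back from $BPGL_n$. These classes are killed by $\res_{E_2}$, because $S_n\to PGL_n$ lifts to $GL_n$ and $H^3(BGL_n)=0$. On the other hand, the value of Schur's class on $\theta_{E_2}$ is the commutator of lifts of $(12)$ and $(34)$, which is non-trivial. By Remark \ref{rk:residue}, $\res_{E_2}\neq0$. Hence $(\res_{E_1},\res_{E_2})$ is surjective, and it is bijective by the bound on $\#H^3(BG)$.

\smallskip

If $\{BG\}\in\Lambda$, then Lemma \ref{lem:approx} and Proposition \ref{prop:codim2} give $[\mu_n]+[\mu_2]=0$. Moreover, $[\mu_2]=[\bbZ/2\bbZ]=[\bbZ]=0$. So $[\mu_n]=0$, and $k(\bbZ/n)$ is rational by Theorem \ref{thm:main}(ii). The assertion over $\bbQ$ follows from the theorem of Plans recalled in Example \ref{ex:cyclic}. \qed

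\end{document}
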